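\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Gz}{{\mathbb G}_0}
\newcommand{\Fat}{{\mathbb P}}
\newcommand{\ZFC}{{\mathsf{ZFC}}}
\newcommand{\CH}{{\mathsf{CH}}}
\newcommand{\Ax}{{\mathsf U}}
\newcommand{\V}{{\mathbf V}}
\newcommand{\W}{{\mathbf W}}
\newcommand{\gen}{{\mathbf g}}
\newcommand{\cont}{{\mathfrak c}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rest}{{\mathord{\restriction}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{On universally measurable colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\ZFC$ decides neither whether the graph $\Gz$ has a
universally measurable countable coloring, nor whether Pettis's theorem
holds for countable covers of Polish groups by universally measurable sets.
\end{abstract}
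\maketitle

\section{Introduction}

A subset of a Polish space is {\em universally measurable} if it is
measurable for the completion of every Borel probability measure. These
sets form a $\sigma$-algebra and are preserved by Borel preimages.
A set of vertices of a graph is {\em independent} if it spans no edge.
A {\em countable coloring} is a partition of the vertices into countably
many independent sets. It is Borel, or universally measurable, if its
pieces are.

Fix $k_n\in\omega$ and $s_n\in 2^n$, for $n\in\omega$, so that for all
$k\in\omega$ and $u\in2^{<\omega}$ there is an $n$ with $k_n=k$ and
$u\subseteq s_n$. The graph $\Gz$ on $2^\omega$ joins
$s_n{}^\frown0^\frown z$ to $s_n{}^\frown1^\frown z$, for all $n\in\omega$
and $z\in2^\omega$. It is the only obstacle to Borel countable colorings.

\begin{theorem}[Kechris, Solecki, Todor\v{c}evi\'c \cite{KST}]\label{kst}
An analytic graph $\Gamma$ on a Polish space has no Borel countable
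coloring if and only if there is a continuous homomorphism from $\Gz$ to
$\Gamma$.
\end{theorem}

A Baire category argument shows that $\Gz$ has no Baire measurable
countable coloring either. Measure behaves differently.

\begin{theorem}[B.~Miller \cite{Mil}]\label{miller}
If $\operatorname{add}({\mathcal N})=\cont$, then $\Gz$ has a universally
measurable coloring with three colors.
\end{theorem}

For each single measure, $\Gz$ can be colored almost everywhere in $\ZFC$.
The extra axiom serves to patch these colorings together. As far as we
know, it has remained open whether the axiom is needed, and whether $\ZFC$
gives any analytic graph that has a universally measurable countable
coloring but no Borel one.

A related problem arises in automatic continuity.

\begin{definition}
A Polish group $H$ has the {\em Pettis property} if, whenever
$H=\bigcup_{k\in\omega}A_k$ with every $A_k$ universally measurable, some
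$A_k^{-1}A_k$ is a neighborhood of the identity.
\end{definition}

For sets with the Baire property the conclusion holds in every Polish group
\cite{Pet}. For universally measurable sets there is the following partial
result.

\begin{theorem}[Christensen \cite{Chr}, Solecki \cite{Sol}]
Abelian Polish groups, and more generally Polish groups that are amenable
at the identity, have the Pettis property.
\end{theorem}

The proofs use Haar null sets, and Solecki showed that this method breaks
down in groups with suitably embedded free subgroups. Rosendal \cite{Ros}
later proved in $\ZFC$ that universally measurable homomorphisms between
Polish groups are continuous, by an argument that bypasses the Pettis
property.

Our main result settles both problems.

\begin{theorem}\label{result}
It is consistent with $\ZFC$ that $\cont=\aleph_2$ and the following hold.
\begin{enumerate}
\item If the vertices of an analytic graph on a Polish space are covered by
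  at most $\aleph_1$ universally measurable independent sets, then the
  graph has a Borel countable coloring. In particular, $\Gz$ has no
  universally measurable countable coloring.
\item Every Polish group has the Pettis property.
\end{enumerate}
Under $\CH$, $\Gz$ has such a coloring and some Polish group fails to have
the Pettis property.
\end{theorem}

\section{In $\ZFC$}

We first derive both parts of theorem \ref{result} from one covering
principle, and then give the counterexample under $\CH$.

A {\em cube} is a partial function $p$ from $\omega$ to $2$. We put
$[p]=\{x\in2^\omega:p\subseteq x\}$, and call the elements of
$\omega\setminus\dom(p)$ the {\em free coordinates} of $p$. A string $u$
{\em agrees with $p$ on} a set $I$ if $u(i)=p(i)$ for all
$i\in I\cap\dom(p)$.

\begin{definition}
Let $k\in\omega$ and $u\in2^{<\omega}$. A {\em $(k,u)$-point} of a cube $p$
is a free coordinate $n$ of $p$ such that $k_n=k$, $u\subseteq s_n$, and
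$s_n$ agrees with $p$ on $[|u|,n)$. The cube is {\em fat} if it has a
$(k,u)$-point for every pair $(k,u)$.
\end{definition}

The empty cube is fat. Fat cubes are a version, with the labels $k$ added,
of the fat Silver trees of Gaspar and Geschke \cite{GG}.

\begin{lemma}\label{basic}
Let $p$ be a fat cube.
\begin{enumerate}
\item For every $(k,u)$, the cube $p$ has infinitely many $(k,u)$-points.
\item Every cube that coincides with $p$ on some interval $[N,\omega)$ is fat.
\item For every $k$ there are $n$ and $z$ such that $k_n=k$ and both
  $s_n{}^\frown0^\frown z$ and $s_n{}^\frown1^\frown z$ belong to $[p]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The following observation holds for every cube $r$.
\begin{quote}
$(*)$ If $u\subseteq u'$ and $u'$ agrees with $r$ on $[|u|,|u'|)$, then
every $(k,u')$-point of $r$ is a $(k,u)$-point of $r$.
\end{quote}
A $(k,u')$-point is at least $|u'|$, so (1) follows by taking $u'$ long.
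If $r$ coincides with $p$ on $[N,\omega)$ and $|u'|\geq N$, then $r$ and $p$
have the same $(k,u')$-points. Together with $(*)$ this gives (2).
For (3) take a $(k,\emptyset)$-point $n$ of $p$.
\end{proof}

\begin{definition}
Axiom $\Ax$: If $2^\omega$ is the union of at most $\aleph_1$ universally
measurable sets, then one of them contains $[p]$ for some fat cube $p$.
\end{definition}

\begin{theorem}\label{conseq}
Axiom $\Ax$ implies statements {\em(1)} and {\em(2)} of theorem \ref{result}.
\end{theorem}
\begin{proof}
(1) Let the universally measurable independent sets $A_\xi$, $\xi<\omega_1$,
cover the vertices of $\Gamma$. If $\Gamma$ has no Borel countable coloring,
theorem \ref{kst} gives a continuous homomorphism $\varphi$ from $\Gz$ to
$\Gamma$. The sets $\varphi^{-1}[A_\xi]$ are universally measurable and
$\Gz$-independent, and they cover $2^\omega$. One of them contains $[p]$ for
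a fat $p$, contrary to lemma \ref{basic}(3).

(2) Suppose that $H=\bigcup_kA_k$ witnesses the failure of the Pettis
property. Fix a complete compatible metric $d$ on $H$. We choose elements
$g_n,\gamma_n\in H$ by recursion, writing
$$h_\sigma=\gamma_{n-1}^{\sigma(n-1)}\cdots\gamma_1^{\sigma(1)}
\gamma_0^{\sigma(0)}\qquad\text{for }\sigma\in2^n.$$
There are elements outside $A_{k_n}^{-1}A_{k_n}$ arbitrarily close to the
identity. Take such an element $g_n$ so close to it that
$\gamma_n=h_{s_n}g_nh_{s_n}^{-1}$ satisfies
$d(\gamma_nh_\sigma,h_\sigma)<2^{-n}$ for all $\sigma\in2^n$.

The limit $\varphi(x)=\lim_nh_{x\rest n}$ is uniform, so
$\varphi:2^\omega\longrightarrow H$ is continuous. Since
$\gamma_nh_{s_n}=h_{s_n}g_n$, for all $n$ and $z$ we have
$$\varphi(s_n{}^\frown1^\frown z)=\varphi(s_n{}^\frown0^\frown z)\,g_n.$$
By Axiom $\Ax$ there are $k$ and a fat $p$ such that $\varphi$ maps $[p]$
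into $A_k$. Lemma \ref{basic}(3) now gives an $n$ with $k_n=k$ and
$g_n\in A_k^{-1}A_k$, contrary to the choice of $g_n$.
\end{proof}

Under $\CH$ the graph $\Gz$ is taken care of by theorem \ref{miller}.
For groups we use Mokobodzki's theorem that $\CH$ implies the existence of
a {\em medial limit} \cite{Mey}. Evaluating a medial limit on characteristic
functions gives a finitely additive probability measure $\nu$ on all subsets
of $\omega$ that vanishes on finite sets and is universally measurable as a
function on $2^\omega$. As in \cite{Sol}, the counterexample comes from free
groups. Let ${\mathbb F}$ be the discrete free group on generators
$a_0,a_1,\dots$.

\begin{theorem}\label{medial}
If there is a medial limit, then the Polish group ${\mathbb F}^\omega$ does
not have the Pettis property.
\end{theorem}
\begin{proof}
Let $\nu$ be as above. Call a letter $b=a_k^{\pm1}$ {\em heavy} for
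$x\in{\mathbb F}^\omega$ if
$$\nu\bigl(\{n:\text{the reduced word $x(n)$ ends with $b$}\}\bigr)\geq1/2.$$
At most two letters are heavy for any $x$. Hence the sets
$$A_j=\{x:\text{no letter $a_k^{\pm1}$ with $k\geq j$ is heavy for $x$}\}$$
cover ${\mathbb F}^\omega$. They are universally measurable because $\nu$ is.

Define $g_k\in{\mathbb F}^\omega$ by $g_k(n)=1$ for $n<k$ and $g_k(n)=a_k$
for $n\geq k$. These elements converge to the identity. Suppose that
$y=xg_k$. For every $n\geq k$, either $x(n)$ ends with $a_k^{-1}$ or $y(n)$
ends with $a_k$. So $a_k^{-1}$ is heavy for $x$, or $a_k$ is heavy for $y$.
Therefore $g_k\notin A_j^{-1}A_j$ whenever $k\geq j$.
\end{proof}

In particular, Axiom $\Ax$ implies that there are no medial limits. Their
nonexistence was first shown to be consistent by Larson \cite{Lar}.

\section{Forcing}

It remains to force Axiom $\Ax$. We identify subsets of $\omega$ with
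elements of $2^\omega$, and write $\lambda$ for the coin-tossing measure.
Fix an enumeration $\langle(l_j,u_j):j\in\omega\rangle$ of
$\omega\times2^{<\omega}$.

Let $\Fat$ be the set of fat cubes, where $q$ is stronger than $p$ if
$q\supseteq p$. By lemma \ref{basic}(2), the union of a generic filter is
an element $\gen$ of $2^\omega$. For a cube $p$ and $\sigma\in2^m$ put
$p^\sigma=\sigma\cup p\rest[m,\omega)$.

An extension $\W'$ of a model $\W$ has the {\em Sacks property} if for every
$f\in\omega^\omega\cap\W'$ there is $S\in\W$ such that $|S(j)|\leq2^j$ and
$f(j)\in S(j)$ for all $j$. The next lemma is proved in \cite{GG} for fat
Silver trees. We give the proof for our version.

\begin{lemma}\label{fusion}
$\Fat$ is proper and has the Sacks property.
\end{lemma}
\begin{proof}
Let $p\in\Fat$, and let $D_j$, $j\in\omega$, be open dense sets. We construct
fat cubes $p=p_0\subseteq p_1\subseteq\cdots$ and numbers
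$0=m_0<m_1<\cdots$ such that $p_{j+1}\rest m_j=p_j\rest m_j$, and $p_j$ has
exactly $j$ free coordinates below $m_j$.

Given $p_j$ and $m_j$, let $\Sigma_j$ consist of the $2^j$ strings in
$2^{m_j}$ that extend $p_j\rest m_j$. Start with $r=p_j$ and go through the
$\sigma\in\Sigma_j$. For each of them, extend $r^\sigma$ to some $r'\in D_j$
and replace $r$ by $r\rest m_j\cup r'\rest[m_j,\omega)$. All these cubes are
fat by lemma \ref{basic}(2). The final cube $r_j$ satisfies
$r_j^\sigma\in D_j$ for every $\sigma\in\Sigma_j$.

Take an $(l_j,u_j)$-point $n\geq m_j$ of $r_j$. Obtain $p_{j+1}$ from $r_j$
by giving each free coordinate $i\in[m_j,n)$ the value $s_n(i)$, and put
$m_{j+1}=n+1$. Then $n$ is an $(l_j,u_j)$-point of $p_{j+1}$ and of all later
cubes.

It follows that $q=\bigcup_jp_j$ is fat. For each $j$, the set
$\{r_j^\sigma:\sigma\in\Sigma_j\}$ is contained in $D_j$, has $2^j$ elements,
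and is predense among the extensions of $q$. If $D_j$ consists of the
conditions that decide $\dot f(j)$, this gives the Sacks property. If the
$D_j$ list the open dense sets in a countable elementary submodel $N$
containing $p$, we carry out each step inside $N$, and then $q$ is
$N$-generic.
\end{proof}

Assume $\CH$ in $\V$. Let $\Fat_{\omega_2}$ be the countable support
iteration of $\Fat$ of length $\omega_2$, let $G$ be generic for it, and
write $\V_\alpha$ for the extension by the first $\alpha$ steps. We use the
following standard facts (see \cite[Chapter 6]{BJ} and \cite{She}).

\begin{theorem}\label{facts}
\begin{enumerate}
\item $\Fat_{\omega_2}$ is proper and $\aleph_2$-c.c. Each $\V_\alpha$ with
  $\alpha<\omega_2$ satisfies $\CH$, and $\V_{\omega_2}$ satisfies
  $\cont=\aleph_2$.
\item If $\alpha\leq\omega_2$ has uncountable cofinality, then every real of
  $\V_\alpha$ belongs to $\V_\beta$ for some $\beta<\alpha$.
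\item Countable support iterations of proper forcings preserve the Sacks
  property. In particular, $\V_{\omega_2}$ has the Sacks property over every
  $\V_\alpha$. \qed
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main}
Axiom $\Ax$ holds in $\V_{\omega_2}$.
\end{theorem}

Here is the plan. A universally measurable set $A$ reflects to some
$\V_\alpha$ (lemma \ref{reflect}). Suppose that $A$ and its complement both
meet every fat extension of a cube $p$. From the next generic real we
define a measure on $[p]$ for which the old points of $A$, and also the old
points of its complement, have outer measure one (theorem \ref{crucial}).
The rest of the iteration preserves this (lemma \ref{outer}), so $A$ is not
measurable.

Bartoszy\'nski \cite{Bar} uses these three steps for category, together
with the device of choosing an old point first and a condition that captures
it afterwards (see also \cite{JS}). Our measure is obtained by reading the
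generic real only on a random set of coordinates.

The first two lemmas are well known.

\begin{lemma}\label{outer}
Suppose that $\W'$ has the Sacks property over $\W$. Every open set
$U\subseteq2^\omega$ in $\W'$ with $\lambda(U)<1$ is contained in an open set
of measure less than $1$ coded in $\W$. Consequently, sets of outer measure
one in $\W$ have outer measure one in $\W'$.
\end{lemma}
\begin{proof}
Take a rational $\delta>0$ with $\lambda(U)<1-\delta$. Write
$U=\bigcup_jC_j$ with every $C_j$ clopen and $\lambda(C_j)\leq\delta4^{-j}$
for $j\geq1$. There is a sequence $S\in\W$ of families of clopen sets such
that $C_j\in S(j)$ and $|S(j)|\leq2^j$. Then $S(0)=\{C_0\}$. For $j\geq1$,
discard the members of $S(j)$ of measure greater than $\delta4^{-j}$. The
union of all the remaining sets contains $U$ and has measure at most
$\lambda(C_0)+\delta<1$.
\end{proof}

\begin{lemma}\label{reflect}
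In $\V_{\omega_2}$, let $A\subseteq2^\omega$. There is a club
$C\subseteq\omega_2$ such that for every $\alpha\in C$ of cofinality
$\omega_1$:
\begin{enumerate}
\item $A\cap\V_\alpha\in\V_\alpha$;
\item if $q\in\V_\alpha$ is a cube and $B$ is $A$ or its complement, then
  $[q]\cap B\neq\emptyset$ implies $[q]\cap B\cap\V_\alpha\neq\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a name $\dot A$ for $A$. In $\V$, choose for every $\beta<\omega_2$ a
family of $\aleph_1$ many $\Fat_\beta$-names that is forced to list
$2^\omega\cap\V_\beta$. For each of these names $\dot x$ choose a maximal
antichain of conditions deciding $\dot x\in\dot A$. These antichains have
size at most $\aleph_1$, so for a given $\beta$ all of them are contained in
$\Fat_{h(\beta)}$ for some $h(\beta)<\omega_2$.

In $\V_{\omega_2}$, increase $h(\beta)$ so that $\V_{h(\beta)}$ contains
witnesses to (2) for the $\aleph_1$ cubes of $\V_\beta$. Let $C$ be the club
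of ordinals closed under $h$. If $\alpha\in C$ has cofinality $\omega_1$,
theorem \ref{facts}(2) gives (2). It also shows that $A\cap\V_\alpha$ can be
computed from $G\cap\Fat_\alpha$ and the chosen antichains.
\end{proof}

\begin{theorem}\label{crucial}
For every fat cube $p$ there is a Borel map
$\Phi_p:2^\omega\times2^\omega\longrightarrow[p]$ with the following
property. If $B\subseteq2^\omega$ belongs to the ground model $\W$ and meets
$[p']$ for every fat $p'\supseteq p$ in $\W$, then $\Fat$ forces over $\W$
that
$$\{R\in2^\omega\cap\W:\Phi_p(\gen,R)\in B\}$$
has outer measure one.
\end{theorem}
\begin{proof}
We work in $\W$. We define the map, prove two lemmas, and then give the
forcing argument.

Let $R=\{n_0<n_1<\cdots\}$ be infinite. By recursion we define free
coordinates $m_0<m_1<\cdots$ of $p$, and a cube $p_R\supseteq p$ whose free
coordinates are exactly the $m_i$.

Suppose that $m_t$ has been defined for $t<i$, and that $p_R\rest a$ has been
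defined, where $a=m_{i-1}+1$ (or $a=0$ if $i=0$). Put $n=n_i$ and $j=k_n$.
Let $w\in2^a$ be the extension of $p_R\rest a$ with $w(m_t)=s_n(n_t)$ for
$t<i$. Let $v$ be the string of length $\max(a,|u_j|)$ that extends $u_j$
and equals $w$ on $[|u_j|,a)$. Let $m_i$ be the least $(l_j,v)$-point of $p$;
note that $m_i\geq|v|\geq a$. On $[a,m_i)$ let $p_R$ equal $p$ where $p$ is
defined, and $s_{m_i}$ elsewhere. Leave $m_i$ free.

Now let $\Phi_p(x,R)$ be the element $y$ of $[p_R]$ such that
$y(m_i)=x(n_i)$ for all $i$. For finite $R$ let $\Phi_p(x,R)$ be a fixed
element of $[p]$. This map is Borel, its definition is absolute, and
$\Phi_p(x,R)$ depends only on $R$ and $x\rest R$.

For a cube $r$ and an infinite $R$ put
$$r^*=p_R\cup\{(m_i,r(n_i)):n_i\in\dom(r)\}.$$
Then $r^*\supseteq p$ and $[r^*]=\{\Phi_p(x,R):x\in[r]\}$.

\begin{lemma}\label{image}
If $R$ is infinite and contains a $(j,\emptyset)$-point of $r$ for every
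$j$, then $r^*$ is fat.
\end{lemma}
\begin{proof}
Let $n=n_i$ be a $(j,\emptyset)$-point of $r$, so that $k_n=j$. We show that
$m_i$ is an $(l_j,u_j)$-point of $r^*$. Let $a$, $w$ and $v$ be as in step
$i$ of the recursion. The coordinate $m_i$ is free in $r^*$, because $n_i$ is
free in $r$. Also $k_{m_i}=l_j$ and $u_j\subseteq v\subseteq s_{m_i}$.

Choose $x\in[r]$ extending $s_n$, and put $y=\Phi_p(x,R)$. Then
$y\in[r^*]$ and $y\rest a=w$. On $[|u_j|,a)$ we have $s_{m_i}=v=w=y$.
On $[|v|,m_i)$ the string $s_{m_i}$ agrees with $p$, so there
$s_{m_i}=p_R=y$. Thus $s_{m_i}$ equals $y$ on $[|u_j|,m_i)$, and hence agrees
with $r^*$ on this interval.
\end{proof}

Say that $R$ {\em splits} a fat cube $q$ if for every $(k,u)$ there are
$(k,u)$-points of $q$ both in $R$ and outside $R$. Such an $R$ is infinite.
By lemma \ref{basic}(1), almost every $R$ splits $q$.

\begin{lemma}\label{split}
If $R$ splits $q$, then there is a cube $r\supseteq q$ such that
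\begin{enumerate}
\item $R$ contains a $(j,\emptyset)$-point of $r$ for every $j$;
\item $r\cup x\rest R$ is fat for every $x\in[r]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $r$ on longer and longer initial segments of $\omega$, always by
the following move. Suppose that $r\rest M$ has been defined. Given
$k\in\omega$ and $u'\in2^M$, choose a $(k,u')$-point $n$ of $q$, let $r$ equal
$s_n$ on $[M,n)$, and leave $n$ free. The result extends $q\rest(n+1)$, and
$n$ is a $(k,u')$-point of $r$. Since $R$ splits $q$, we can choose $n$ in $R$
or outside $R$, as we wish.

Stage $j$ begins with one move in which $k=j$, the string $u'$ extends
$r\rest M$, and $n\in R$. By $(*)$, this $n$ is a $(j,\emptyset)$-point of
$r$. This secures (1). Put $N_j=n+1$.

The stage continues with one move for each pair $(k,u)$ such that $k\leq j$
and $u\in2^{N_j}$. In that move we take for $u'\in2^M$ an extension of $u$
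that agrees with $r$ on $[N_j,M)$, and we choose $n\notin R$. By $(*)$, this
$n$ is a $(k,u)$-point of $r$. Moreover, $r$ has no free coordinates in
$R\cap[N_j,n]$.

To check (2), let $x\in[r]$ and $q'=r\cup x\rest R$. Given a pair $(k,u_*)$,
take $j\geq k$ with $N_j\geq|u_*|$. Let $u\in2^{N_j}$ extend $u_*$ and equal
$x$ on $[|u_*|,N_j)$. Let $n$ be the point chosen for $(k,u)$ at stage $j$.
The cubes $q'$ and $r$ coincide on $[N_j,n]$, so $n$ is a $(k,u)$-point of
$q'$. Since $q'\subseteq x$, the string $u$ agrees with $q'$ on
$[|u_*|,N_j)$. By $(*)$, $n$ is a $(k,u_*)$-point of $q'$.
\end{proof}

We can now finish the proof of theorem \ref{crucial}. Let $\dot X$ be a name
for the set in its statement, and suppose that some condition forces that
$\dot X$ has outer measure less than one. By lemmas \ref{fusion} and
\ref{outer}, there are $q\in\Fat$ and an open set $U$ in $\W$ such that
$\lambda(U)<1$ and $q\Vdash\dot X\subseteq U$.

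Choose $R\notin U$ that splits $q$, and take $r\supseteq q$ as in lemma
\ref{split}. By lemma \ref{image}, $r^*$ is a fat extension of $p$, so
$[r^*]$ meets $B$. Thus there is $x\in[r]$ with $\Phi_p(x,R)\in B$. The cube
$q'=r\cup x\rest R$ is a condition extending $q$, and it forces
$\gen\rest R=x\rest R$. Hence
$$q'\Vdash\Phi_p(\gen,R)=\Phi_p(x,R)\in B.$$
So $q'\Vdash R\in\dot X$, although $R\notin U$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
In $\V_{\omega_2}$, let the universally measurable sets $A_\xi$,
$\xi<\omega_1$, cover $2^\omega$. Choose $\alpha<\omega_2$ of cofinality
$\omega_1$ that satisfies the conclusion of lemma \ref{reflect} for all of
them. Let $\gen\in\V_{\alpha+1}$ be the generic real added at step $\alpha$.
Choose $\xi$ with $\gen\in A_\xi$, and put
$$A=A_\xi,\qquad B_0=A\cap\V_\alpha,\qquad
B_1=(2^\omega\cap\V_\alpha)\setminus A.$$
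Both $B_0$ and $B_1$ belong to $\V_\alpha$. In $\V_\alpha$ define
$$D=\{q\in\Fat:[q]\cap B_0=\emptyset\text{ or }[q]\cap B_1=\emptyset\}.$$

We claim that $D$ is dense. If not, some $p$ has no extension in $D$. Then
theorem \ref{crucial} applies over $\V_\alpha$ to $p$ and each of $B_0$,
$B_1$. So the sets
$$X_i=\{R\in2^\omega\cap\V_\alpha:\Phi_p(\gen,R)\in B_i\},\qquad i=0,1,$$
have outer measure one in $\V_{\alpha+1}$. By theorem \ref{facts}(3) and
lemma \ref{outer}, they have outer measure one in $\V_{\omega_2}$.

In that model, the set $Y=\{R:\Phi_p(\gen,R)\in A\}$ is
$\lambda$-measurable, being a Borel preimage of $A$. It contains $X_0$, so
$\lambda(Y)=1$. It is disjoint from $X_1$, so $\lambda(Y)=0$. This
contradiction proves the claim.

By genericity, $\gen\in[q]$ for some $q\in D$. Since $\gen\in A$, lemma
\ref{reflect}(2) shows that $[q]$ meets $B_0$. Hence $[q]$ is disjoint from
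$B_1$. Applying lemma \ref{reflect}(2) to the complement of $A$, we conclude
that $[q]\subseteq A$ in $\V_{\omega_2}$.
\end{proof}

Theorem \ref{result} follows from theorems \ref{miller}, \ref{conseq},
\ref{medial} and \ref{main}.

The proof of theorem \ref{main} used $\Fat$ at only one step, chosen from a
club. Stationary subsets of $\omega_2$ are preserved by $\aleph_2$-c.c.\
forcing, so the same proof gives a more general statement.

\begin{theorem}
Assume $\CH$. Consider a countable support iteration of length $\omega_2$
such that
\begin{enumerate}
\item every iterand is forced to be proper, to have size at most $\cont$,
  and to have the Sacks property;
\item the $\alpha$-th iterand is forced to be $\Fat$ for stationarily many
  $\alpha$ of cofinality $\omega_1$.
\end{enumerate}
Then Axiom $\Ax$ holds in the extension. \qed
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Bar}
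T.~Bartoszy\'nski.
\newblock On perfectly meager sets.
\newblock {\em Proc. Amer. Math. Soc.}, 130:1189--1195, 2002.

\bibitem{BJ}
T.~Bartoszy\'nski and H.~Judah.
\newblock {\em Set Theory: On the Structure of the Real Line}.
\newblock A.~K.~Peters, 1995.

\bibitem{Chr}
J.~P.~R. Christensen.
\newblock On sets of Haar measure zero in abelian Polish groups.
\newblock {\em Israel J. Math.}, 13:255--260, 1972.

\bibitem{GG}
M.~Gaspar and S.~Geschke.
\newblock Borel chromatic numbers of closed graphs and forcing with uniform
  trees.
\newblock arXiv:2208.06914.

\bibitem{JS}
H.~Judah and S.~Shelah.
\newblock Killing Luzin and Sierpi\'nski sets.
\newblock {\em Proc. Amer. Math. Soc.}, 120:917--920, 1994.

\bibitem{KST}
A.~S. Kechris, S.~Solecki, and S.~Todor\v{c}evi\'c.
\newblock Borel chromatic numbers.
\newblock {\em Adv. Math.}, 141:1--44, 1999.

\bibitem{Lar}
P.~B. Larson.
\newblock The filter dichotomy and medial limits.
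\newblock {\em J. Math. Log.}, 9:159--165, 2009.

\bibitem{Mey}
P.-A. Meyer.
\newblock Limites m\'ediales, d'apr\`es Mokobodzki.
\newblock In {\em S\'eminaire de Probabilit\'es VII}, Lecture Notes in Math.
  321, pages 198--204. Springer, 1973.

\bibitem{Mil}
B.~D. Miller.
\newblock Measurable chromatic numbers.
\newblock {\em J. Symbolic Logic}, 73(4):1139--1157, 2008.

\bibitem{Pet}
B.~J. Pettis.
\newblock On continuity and openness of homomorphisms in topological groups.
\newblock {\em Ann. of Math.}, 52:293--308, 1950.

\bibitem{Ros}
C.~Rosendal.
\newblock Continuity of universally measurable homomorphisms.
\newblock {\em Forum Math. Pi}, 7:e5, 2019.

\bibitem{She}
S.~Shelah.
\newblock {\em Proper and Improper Forcing}.
\newblock Springer, second edition, 1998.

\bibitem{Sol}
S.~Solecki.
\newblock Amenability, free subgroups, and Haar null sets in non-locally
  compact groups.
\newblock {\em Proc. London Math. Soc.}, 93:693--722, 2006.

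\end{thebibliography}

\end{document}
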